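\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\cG}{\check{G}}
\newcommand{\cL}{\check{\Lambda}}
\newcommand{\ck}{\check{\kappa}}
\newcommand{\ca}{\check{\alpha}}
\newcommand{\cb}{\check{\beta}}
\newcommand{\crho}{\check{\rho}}
\newcommand{\cgk}{\widehat{\check{\mathfrak{g}}}_{\check{\kappa}}}
\newcommand{\Io}{\mathring{I}}
\newcommand{\wt}{\widetilde}
\newcommand{\on}{\operatorname}
\newcommand{\Hom}{\operatorname{Hom}}
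\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Whit}{\mathsf{Whit}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\md}{\text{\textendash}\mathsf{mod}}

\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem*{theo*}{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{pro}[subsubsection]{Proposition}
\newtheorem{conj}[subsubsection]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Fundamental local equivalences via the Jantzen sum formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Campbell--Dhillon--Raskin proved the fundamental local equivalences of quantum geometric Langlands at good levels. We give a more elementary proof, which applies at every nondegenerate level. It rests on the fact that a deformed highest weight category, subject to a condition on the socles of its standard objects, is determined by its Jantzen sum formula.
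\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $G$ be a complex reductive group and $\kappa$ a nondegenerate level. Quantum geometric Langlands relates the pair $(G,\kappa)$ to a dual pair $(\cG,\ck)$. In the classical theory, the dual group enters through spherical sheaves on the affine Grassmannian. At a general level there are too few of these, and Gaitsgory and Lurie proposed to use Whittaker sheaves instead.

\subsection{}
Write $\Whit_\kappa^{\on{sph}}$ and $\Whit_\kappa^{\on{aff}}$ for the DG categories of $\kappa$-twisted Whittaker $D$-modules on $\fL G/\fL^+G$ and $\fL G/I$. They are to be compared with Harish-Chandra modules for the dual affine Lie algebra.

\begin{conj}[Gaitsgory--Lurie \cite{Gai08}]\label{c:sph}
The DG categories $\Whit_\kappa^{\on{sph}}$ and $\cgk\md^{\fL^+\cG}$ are equivalent.
\end{conj}

\begin{conj}[Gaitsgory \cite{Gai16}]\label{c:aff}
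The DG categories $\Whit_\kappa^{\on{aff}}$ and $\cgk\md^{\check I}$ are equivalent.
\end{conj}

The main theorem of \cite{CDR} establishes both statements when $\kappa$ is \emph{good}. This excludes the rational levels whose denominator, on some simple factor, is divisible by a bad prime. We reprove that theorem, and the restriction disappears along the way.

\begin{theo*}
Conjectures \ref{c:sph} and \ref{c:aff} hold for every reductive group $G$ and every nondegenerate level $\kappa$.
\end{theo*}

As in \cite{CDR}, the equivalences depend on choices, and nothing is claimed about factorization.

\subsection{Related works}

\subsubsection{}
Gaitsgory \cite{Gai08} treated the spherical case at irrational level. The proof in \cite{CDR} has three stages. The Whittaker category is cut into blocks using the twisted Hecke category. Each block is identified with a block of Category $\mathscr{O}$ for $\widehat{\fg}$, by means of $\mathscr{W}$-algebras, the affine Skryabin theorem and localization; this is where goodness is needed. Finally, one passes from $\fg$ to $\check\fg$ by matching integral Weyl groups and applying Fiebig's theorem \cite{Fie06}.

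\subsubsection{}
Several later works bear on this argument. Campbell--Dhillon \cite{CD} developed its second stage into a singular localization theorem. Dhillon--Li--Yun--Zhu \cite{DLYZ} described twisted affine Hecke categories by Soergel bimodules and proved their quantum Langlands duality. Yang \cite{Yang} related $\Whit^{\on{aff}}_\kappa$ to the mixed quantum group. It was already suggested in \cite{CDR} that a Soergel functor on the Whittaker category should remove the hypothesis on $\kappa$, and our argument bears this out.

\subsection{Methods}
We compare the two categories directly. Each deforms over $\C[\![u,v]\!]$ when one perturbs the level and the character of the Iwahori subgroup. We show that such a deformation is determined by its Jantzen sum formula, provided each standard object has a single standard composition factor and this factor is its socle. For Kac--Moody modules the sum formula is that of Kac--Kazhdan. For Whittaker sheaves we obtain it from a calculation on the plane. The two formulas turn out to be identical.

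\subsection{Comparison}

\subsubsection{}
None of the three stages above appears here, and we use no result of \cite{CDR}, \cite{CD}, \cite{DLYZ} or \cite{Fie06}. In particular, there is no Hecke category, no matching of Coxeter systems and no case analysis on root systems. Apart from standard facts on holonomic $D$-modules and quasi-hereditary algebras, we quote the Kac--Kazhdan determinant and some foundational properties of the two DG categories. These are stated in Section \ref{s:prelim}.

\subsubsection{}
The individual techniques have a history. Reduction to codimension one goes back to Andersen--Jantzen--Soergel \cite{AJS}. Proposition \ref{p:V} is an axiomatic form of Fiebig's description of modules with Verma flags by moment graphs \cite{Fie08}. Comparing highest weight categories through a common quotient is Rouquier's method \cite{Rou}. Its use over a base of dimension two, and the role of the socle condition, come from \cite{RSVV} and \cite{Los16}; see also \cite{Los23}. The intertwining functors are those of \cite{BB83}, written on the plane bundles of \cite{KL}. Deriving a sum formula from simple intertwiners is familiar from \cite{AL}, and our treatment of socles of Whittaker sheaves adapts \cite{BBM}. The passage to parahoric subgroups and the reductions in the appendix follow the plan of \cite{CDR}.

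\section{Preliminary material}\label{s:prelim}

\subsection{Groups and levels}

\subsubsection{}
Fix a pinning of $G$, with $T\subset B\supset N$, finite simple roots $\alpha_i$ for $i\in\mathscr I$, Weyl group $W_f$, coweight lattice $\cL$ and coroot lattice $\check Q$. Let $I\subset\fL^+G\subset \fL G$ be the Iwahori subgroup, arc group and loop group, and $\Io$ the prounipotent radical of $I$. A subset $\mathscr J\subset\mathscr I$ determines parahoric subgroups $I\subset P\subset\fL^+G$ and $\check I\subset\check P\subset\fL^+\cG$.

\subsubsection{}
A level is an invariant symmetric form $\kappa$ on $\fg$, and $\kappa_c$ is $-\frac12$ times the Killing form. We call $\kappa$ nondegenerate if $\kappa-\kappa_c$ is. The dual level is then defined by asking that $\kappa-\kappa_c$ and $\ck-\ck_c$ restrict to dual forms on $\ft$ and $\ft^*$.

For $G$ simple, let $\kappa_b$ be the form for which short coroots have squared length two. We put
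\[
|\mu|^2=\kappa_b(\mu,\mu),\qquad c_\alpha=\tfrac12|\ca|^2\in\{1,2,3\},\qquad \kappa=\kappa_c+k\kappa_b .
\]
Note that $\kappa_c\in\Z\kappa_b$. A nondegenerate level is positive if $k\in\mathbb Q_{>0}$, and negative otherwise.

\subsection{Affine roots}\label{ss:roots}
Let $G$ be simple and adjoint. The group $\wt W=W_f\ltimes\cL$ acts on $\cL$, with the loop $\lambda(t)$ translating by $-\lambda$. We view the real affine root $\beta=\alpha+n$ of $\fg_\alpha t^n$ as the function $\beta(\mu)=\langle\alpha,\mu\rangle+n$. It is positive if $n>0$, or if $n=0$ and $\alpha>0$. We write $\alpha_s$ for the root of a simple affine reflection $s$. One has
\begin{equation}\label{e:norm}
s_\beta\mu=\mu-\beta(\mu)\ca,\qquad |s_\beta\mu|^2-|\mu|^2=2c_\alpha n\,\beta(\mu).
\end{equation}
For $\mu\in\cL$, consider the finite set
\[
\Inv(\mu)=\{\beta>0:\beta(\mu)<0\}.
\]
Fix a total order on $\cL$ such that $\nu<\mu$ if $|\nu|<|\mu|$, or if $|\nu|=|\mu|$ and $\langle\rho,\nu\rangle>\langle\rho,\mu\rangle$. Every element has finitely many predecessors. By \eqref{e:norm}, we have $s_\beta\mu<\mu$ for $\beta\in\Inv(\mu)$.

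\subsection{$D$-modules}

\subsubsection{}
For $f$ smooth of relative dimension $d$, we write $f^\dagger=f^*[d]=f^![-d]$. For $f$ affine, $f_*$ is right $t$-exact and $f_!$ is left $t$-exact on holonomic complexes. All functors are extended to ind-holonomic complexes by continuity.

\subsubsection{}\label{sss:baby}
Put $\Whit_\kappa(P)=D_\kappa(\fL G/P)^{\fL N,\psi}$. Suppose $G$ is adjoint. After translating by $\crho(t)$, we may take $\psi$ to be the character which is nontrivial exactly on the root subgroups of the $\alpha_i+0$. We also write $\psi$ for the character of $\Io$ with the same description. By \cite[Theorem 2.7.1]{Ras21}, for any DG category $\sD$ with an action of $\fL G$ at level $\kappa$, the $!$-averaging functor
\[
\on{Av}_!:\sD^{\Io,\psi}\to\sD^{\fL N,\psi}
\]
is defined and fully faithful.

\subsection{Affine Lie algebras}

\subsubsection{}\label{sss:km}
The DG category $\cgk\md^{\check P}$ is compactly generated by the modules induced from finite dimensional representations of $\check P$. Its bounded below part is the bounded below derived category of Harish-Chandra modules for $(\cgk,\check P)$; see \cite{FG} and \cite[Appendix A]{Ras21}. Semi-infinite cohomology identifies its dual with the same category at level $2\ck_c-\ck$; see \cite[Section 9]{Ras20}. We need this duality only at positive level.

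\subsubsection{}\label{sss:kk}
The Shapovalov form gives a map from the Verma module of highest weight $\lambda$ over an affine algebra to its contragredient dual. By \cite[Theorem 1]{KK}, its determinant on the weight space $\lambda-\zeta$ is a nonzero constant times
\[
\prod_{\gamma>0}\ \prod_{j\geq1}\Big((\lambda+\widehat\rho,\gamma)-\tfrac j2(\gamma,\gamma)\Big)^{\mathsf p(\zeta-j\gamma)} .
\]
Here $\gamma$ runs over the positive roots with multiplicity, and $\mathsf p$ is the Kostant partition function.

\subsection{Highest weight categories}
The following familiar lemma reduces us to abelian categories.

\begin{lem}\label{l:dg}
Let $\sD$ be a cocomplete DG category with a $t$-structure. Let $\sA\subset\sD^\heartsuit$ be a Serre subcategory of finite length objects, with simples $L_1,L_2,\dots$. Suppose given maps $\Delta_i\twoheadrightarrow L_i\hookrightarrow\nabla_i$ in $\sA$ whose kernel and cokernel involve only the $L_j$ with $j<i$. Suppose the $\Delta_i$ are compact generators, and that $\on{RHom}_\sD(\Delta_i,\nabla_j)$ is $\C$ for $i=j$ and zero otherwise. Then $\sD\simeq\on{Ind}D^b(\sA)$.
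\end{lem}

\begin{proof}
Let $\sA_n$ be the Serre subcategory generated by $L_1,\dots,L_n$. Its triangulated hull is generated by $\Delta_1,\dots,\Delta_n$, and also by $\nabla_1,\dots,\nabla_n$. It follows that $\Delta_n$ and $\nabla_n$ are the projective cover and injective hull of $L_n$ in $\sA_n$, and that $\on{End}L_n=\C$. Moreover $\Ext^2_{\sA_n}(\Delta_i,\nabla_j)=0$, since it injects into the corresponding group for $\sD$. By \cite[Sections 3.2--3.3]{BGS}, all higher $\Ext_{\sA_n}(\Delta_i,\nabla_j)$ vanish. Thus $D^b(\sA_n)\to\sD$ is fully faithful. The union of the images consists of compact objects and generates $\sD$.
\end{proof}

\section{Fundamental local equivalences}

Throughout this section $G$ is simple and adjoint, and $\kappa$ is negative. The remaining cases are derived in Appendix \ref{a:general}.

\subsection{Overview of the argument}
In Section \ref{ss:graph} we attach to $\kappa$ a labelled graph $\Gamma$ and say what it means for a category to \emph{realize} $\Gamma$. In Section \ref{ss:rigid} we prove that a realization is unique. Sections \ref{ss:km} and \ref{ss:whit} construct two realizations, one from Kac--Moody modules and one from Whittaker sheaves. The equivalences follow by setting the deformation parameters to zero.

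Langlands duality enters only through the equation
\[
m+nkc_\alpha=0,\qquad m,n\in\Z .
\]
For $G$, it says that the root $\alpha+n$ is integral at level $\kappa$. For $\cG$, it says that the root $\ca+m$ is integral at level $\ck$.

\subsection{The graph and its realizations}\label{ss:graph}

\subsubsection{}
Let $R=\C[\![u,v]\!]$, with maximal ideal $\fm$. Choose $\tau_1,\tau_2\in\ft$ such that the numbers $\langle\alpha_i,\tau_j\rangle$ are algebraically independent over $\mathbb Q$, and put $\tau=u\tau_1+v\tau_2$. To $\beta=\alpha+n$ attach the linear form
\[
\ell_\beta=\langle\alpha,\tau\rangle+nv\in R .
\]
The forms $\ell_\beta$ for $\beta>0$ are pairwise non-proportional.

The graph $\Gamma$ has vertex set $\cL$. It has an edge $\mu\to s_\beta\mu$, labelled by $\ell_\beta$, for each $\beta=\alpha+n$ in $\Inv(\mu)$ with $nkc_\alpha\in\Z$. Edges decrease the order, and no vertex lies on two edges with the same label.

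\subsubsection{}
An \emph{arc} is a local homomorphism of $\C$-algebras $\phi:R\to\C[\![\epsilon]\!]$ which kills no $\ell_\beta$. It makes
\[
\EE=\C(\!(\epsilon)\!)/\C[\![\epsilon]\!]
\]
into a union of $R$-modules of finite length.

\subsubsection{}
Let $\sC$ be an $R$-linear abelian category whose objects have finite length and whose $\Hom$ spaces are finite dimensional over $\C$. Suppose its simple objects $L_\mu$ are indexed by $\cL$, and define the Serre subcategories $\sC_{\le\mu}$ and $\sC_{<\mu}$ accordingly. We say that $\sC$ \emph{realizes} $\Gamma$ if the following hold for every $\mu$.
\begin{enumerate}
\item[(H)] There is an exact $R$-linear functor $r_\mu$ from $\sC_{\le\mu}$ to finite length $R$-modules, with kernel $\sC_{<\mu}$. It has a left adjoint $\Delta_\mu$ and a right adjoint $\nabla_\mu$, both exact and fully faithful.

\item[(S)] Call the objects $\Delta_\nu(\C)$ \emph{standard}. Then $\Delta_\mu(\C)$ has exactly one standard composition factor, counted with multiplicity, and this factor is its socle.

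\item[(J)] Let $\sigma_\mu:\Delta_\mu\to\nabla_\mu$ be the canonical map. For every arc $\phi$, the map of ind-objects $\sigma_\mu(\EE)$ is surjective. Its kernel has finite length, with class in the Grothendieck group
\[
\sum_{\mu\overset{\ell}{\to}\nu}\ord\phi(\ell)\cdot[\nabla_\nu(\C)],
\]
the sum being over the edges leaving $\mu$.
\end{enumerate}
We write $\sC^\circ$ for the full subcategory of objects killed by $\fm$.

\subsection{Uniqueness of realizations}\label{ss:rigid}

\begin{theo}\label{t:rigid}
Any two realizations of $\Gamma$ are related by an $R$-linear equivalence which preserves the labels of the simple objects.
\end{theo}

The proof occupies this subsection. Fix a realization $\sC$.

\subsubsection{}
By \cite[Chapter IV]{Gab}, $\sC$ is the category of finite dimensional discrete modules over a pseudocompact $R$-algebra, with orthogonal idempotents $e_\mu$ such that $\dim e_\mu M=[M:L_\mu]$. Let $A_\mu$ be the quotient corresponding to $\sC_{\le\mu}$. The functors $r_\mu$ and $M\mapsto e_\mu M$ are isomorphic, as both are pro-represented by the projective cover of $L_\mu$. Condition (H) therefore says that $e_\mu A_\mu e_\mu=R$, and that $A_\mu e_\mu$ and $e_\mu A_\mu$ are free $R$-modules of finite rank. The two adjoints are given by tensoring with the modules
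\[
\Delta_\mu=A_\mu e_\mu,\qquad \nabla_\mu=\Hom_R(e_\mu A_\mu,R),
\]
and $\sigma_\mu$ comes from the product $e_\mu A_\mu\times A_\mu e_\mu\to R$.

By (J), this pairing is nondegenerate over the fraction field of $R$. So the composite
\[
A_\mu e_\mu\otimes_R e_\mu A_\mu\to A_\mu\to\on{End}_R(\Delta_\mu)
\]
is injective, and the ideal generated by $e_\mu$ is $\Delta_\mu\otimes_R\nabla_\mu^*$. The quotient by this ideal is the algebra of $\sC_{<\mu}$. By induction, $A_\mu$ is free of finite rank and split quasi-hereditary over $R$.

\subsubsection{}
Fix one of the algebras $A=A_{\mu_0}$. Until further notice, all vertices are $\le\mu_0$. As for any split quasi-hereditary algebra \cite[Section 4.1]{Rou}, we have
\begin{equation}\label{e:orth}
\Ext^j_A(\Delta_\nu,\nabla_\mu)=\begin{cases}R&\nu=\mu,\ j=0,\\0&\text{otherwise.}\end{cases}
\end{equation}
For an $A$-module $M$, put $M^{\ge\mu}=\sum_{\nu\ge\mu}Ae_\nu M$. Let $\sF$ be the category of those $M$ for which each $M^{\ge\mu}/M^{>\mu}$ is a finite sum of copies of $\Delta_\mu$. It contains the finitely generated projectives. For a prime $\fp\subset R$ with residue field $\C(\fp)$, define $\sF_\fp$ in the same way over $R_\fp$.

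\begin{lem}\label{l:codim}
Localize at a prime $\fp$ of height one. Then $\Hom(\Delta_\nu,\Delta_\mu)=0$ for $\nu\ne\mu$. The group $\Ext^1(\Delta_\nu,\Delta_\mu)$ is $\C(\fp)$ if there is an edge $\mu\to\nu$ whose label generates $\fp$, and is zero otherwise.
\end{lem}

\begin{proof}
We first show that for every vertex $\lambda$, up to a unit of $R$,
\begin{equation}\label{e:det}
\det(\sigma_\mu:e_\lambda\Delta_\mu\to e_\lambda\nabla_\mu)=\prod_{\mu\overset{\ell}{\to}\nu}\ell^{\,\on{rk}e_\lambda\nabla_\nu}.
\end{equation}
Write the ratio of the two sides as $g/h$, with $g,h\in R$ coprime. By (J), $g$ and $h$ vanish to the same order along every arc. Suppose one of them, say $g$, is not a unit. Normalizing a branch of $g=0$ gives a local map $R\to\C[\![\epsilon]\!]$ which kills $g$ but not $h$. A generic perturbation of it in high order is an arc along which $g$ vanishes to higher order than $h$. This contradiction proves \eqref{e:det}.

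Now localize. If no edge leaving $\mu$ has label in $\fp$, then $\sigma_\mu$ is an isomorphism and we conclude by \eqref{e:orth}. Otherwise there is a unique such edge $\mu\to\nu$, and no such edge leaves $\nu$. So $\sigma_\nu$ is an isomorphism, and hence $\nabla_\nu/\fp\nabla_\nu$ is simple. By unitriangularity, the composition factors of a finite length $A_\fp$-module $M$ are determined by the lengths of the $R_\fp$-modules $e_\lambda M$. Thus \eqref{e:det} yields an exact sequence
\[
0\to\Delta_\mu\to\nabla_\mu\to\nabla_\nu/\fp\nabla_\nu\to0,
\]
and we again conclude by \eqref{e:orth}.
\end{proof}

\subsubsection{}\label{sss:local}
The lemma describes $\sF_\fp$ completely. The edges with label in $\fp$ partition the vertices into singletons and pairs, and $\sF_\fp$ is the corresponding direct sum. A singleton contributes the free $R_\fp$-modules. A pair $\mu\to\nu$ contributes the extensions
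\[
0\to\Delta_\mu\otimes U'\to M\to\Delta_\nu\otimes U\to0
\]
with $U,U'$ free. These are classified by linear maps $U/\fp U\to U'/\fp U'$. A morphism is a pair of maps, on $U$ and on $U'$, compatible with the extension classes. In particular, a nonsplit extension with $U=U'=R_\fp$ has endomorphism ring
\begin{equation}\label{e:pair}
Z_{\mu\nu}=\{(z_\mu,z_\nu)\in R_\fp^2: z_\mu\equiv z_\nu\bmod\fp\}.
\end{equation}

\subsubsection{}
Consider the algebra
\[
Z=\Big\{(z_\mu)\in\prod_{\mu\le\mu_0}R:\ z_\mu\equiv z_\nu\bmod\ell\ \text{ for each edge }\mu\overset{\ell}{\to}\nu\Big\}.
\]
Let $R_\mu$ denote $R$, with $Z$ acting through $z_\mu$. Let $\sG$ be the category of $Z$-modules $E$ having a filtration by submodules $E^{\ge\mu}$ such that $E^{\ge\mu}/E^{>\mu}$ is a finite sum of copies of $R_\mu$. This filtration is unique, since $Z$ becomes a product of fields over the fraction field of $R$. Note that $\sG$ depends only on $\Gamma$.

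Let $e\in A$ be the sum of the $e_\nu$ for which $L_\nu$ is standard, and put $\mathbb VM=eM$. By (S), each $e\Delta_\mu$ has rank one, so it defines a character $eAe\to R$.

\begin{pro}\label{p:V}
These characters identify $eAe$ with $Z$, and $\mathbb V:\sF\to\sG$ is an equivalence.
\end{pro}

\begin{proof}
\emph{Step 1: the algebra.} The projective module $Ae$ contains $\Delta_\mu$ with multiplicity $\on{rk}e\nabla_\mu=\on{rk}e\Delta_\mu=1$. Let $\fp$ have height one. For a pair $\mu\to\nu$ as in Section \ref{sss:local}, the module $\Delta_\nu$ is not projective over $A_\fp$. So the corresponding summand of $(Ae)_\fp$ is a nonsplit extension. By \eqref{e:pair}, we get $(eAe)_\fp=Z_\fp$. Both $eAe$ and $Z$ are the intersections of their localizations in height one, so they are equal.

\emph{Step 2: codimension one.} Define $\sG_\fp$ over $R_\fp$ in the same way as $\sG$. It has the same description as $\sF_\fp$. Indeed, for a pair $\mu\to\nu$, the sequence
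\[
0\to R_{\mu,\fp}\to Z_{\mu\nu}\to R_{\nu,\fp}\to0
\]
shows that $\Ext^1_{Z_\fp}(R_{\nu,\fp},R_{\mu,\fp})=\C(\fp)$, and represents a generator. This sequence is obtained by applying $\mathbb V$ to the summand of $(Ae)_\fp$ above. So $\mathbb V$ matches extension classes, and $\sF_\fp\to\sG_\fp$ is an equivalence.

\emph{Step 3: full faithfulness.} For $M,M'\in\sF$, the $R$-modules $\Hom_A(M,M')$ and $\Hom_Z(\mathbb VM,\mathbb VM')$ are kernels of maps between finite free modules, hence reflexive. By Step 2 they agree in codimension one, so they agree.

\emph{Step 4: essential surjectivity.} Let $\mathbb U=\Hom_Z(eA,-)$ be the right adjoint of $\mathbb V$. Then $\mathbb{VU}=\on{id}$. Since $A\in\sF$, Steps 2 and 3 give $\mathbb{UV}=\on{id}$ on $\sF_\fp$ and on $\sF$. Given $E\in\sG$, consider the bottom step of its filtration,
\[
0\to R_\mu^{\oplus d}\to E\to E'\to0 .
\]
By induction on the number of steps, $E'=\mathbb VM'$, where $M'\in\sF$ involves only vertices less than $\mu$. Applying $\mathbb U$, we obtain exact sequences
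\[
0\to\Delta_\mu^{\oplus d}\to\mathbb UE\to M''\to0,\qquad 0\to M''\to M'\to C\to0,
\]
with $eC=0$. It suffices to prove $C=0$.

By Step 2, $C$ vanishes in codimension one, so it has finite length. The $R$-module $\mathbb UE$ is reflexive, hence free, because $R$ is regular of dimension two. Thus $\Hom_R(\C,M')$ and $\Ext^1_R(\C,\mathbb UE)$ vanish, and we get $A$-linear injections
\[
\Hom_R(\C,C)\hookrightarrow\Ext^1_R(\C,M'')\hookrightarrow\Ext^2_R(\C,\Delta_\mu^{\oplus d})\simeq\Delta_\mu(\C)^{\oplus d}.
\]
By (S), no nonzero submodule of the last term is killed by $e$. Hence $\Hom_R(\C,C)=0$, and so $C=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rigid}]
Mark the objects attached to a second realization with primes. Proposition \ref{p:V} gives an equivalence $\sF\simeq\sG\simeq\sF'$ sending $\Delta_\mu$ to $\Delta'_\mu$. A map in $\sF$ is surjective if and only if it is surjective on every $M^{\ge\mu}/M^{>\mu}$, and this can be tested after applying $\mathbb V$. The finitely generated projective $A$-modules are the objects of $\sF$ onto which every surjection in $\sF$ splits. So the equivalence preserves projectives.

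Its quasi-inverse therefore sends $A'$ to a projective generator $Q$ of $A$-modules. The functor $\Hom_A(Q,-)$ is an $R$-linear equivalence of module categories extending $\sF\simeq\sF'$. It preserves the labels of the $\Delta_\mu$, hence of their simple quotients, and it restricts to $\sC_{\le\mu_0}\simeq\sC'_{\le\mu_0}$.

Finally, let $\mu_0$ increase. The algebras $eAe$ form a system of surjections, which on both sides are the coordinate projections between the algebras $Z$. So the equivalences $\sF\simeq\sF'$ extend one another up to isomorphism. The same is then true of the equivalences of module categories, since an exact functor is determined by its restriction to projectives. Their union is the desired equivalence.
\end{proof}

\subsection{The Kac--Moody realization}\label{ss:km}

\subsubsection{}
Consider the $R$-valued level $\ck_c+(1-v)(\ck-\ck_c)$ for $\cG$. Let $\sC^{\on{KM}}$ be the category of smooth $R$-linear representations of the affine algebra at this level which
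\begin{itemize}
\item have finite length and are killed by a power of $\fm$;
\item are integrable for the prounipotent radical of $\check I$;
\item are direct sums of weight spaces on which $\check\ft$ acts by $\lambda+\tau$, for $\lambda\in\cL$.
\end{itemize}
Then $\sC^{\on{KM},\circ}$ is the category of finite length objects in $\cgk\md^{\check I,\heartsuit}$. We let $L_\mu$ be the simple module of highest weight $-\mu-\crho$. For a finite length $R$-module $E$, let $\Delta_\mu(E)$ and $\nabla_\mu(E)$ be the Verma and dual Verma modules whose highest weight space is $E$, of weight $-\mu-\crho+\tau$.

\begin{pro}\label{p:km}
The category $\sC^{\on{KM}}$ realizes $\Gamma$.
\end{pro}

\begin{proof}
We bigrade all modules by $\cL$ and by the generalized eigenvalues of the Sugawara operator $L_0$. On the top of $\Delta_\mu(\C)$, this operator acts by $\frac k2(|\mu|^2-|\crho|^2)$.

(H) Suppose that the top bidegree of $\Delta_\nu(\C)$ is obtained from that of $\Delta_\mu(\C)$ by adding a nonempty sum of negative affine roots. We claim that $\nu<\mu$. Indeed, $d=\frac k2(|\nu|^2-|\mu|^2)$ is a nonnegative integer. If $d>0$, then $k$ is rational, hence $k<0$, and so $|\nu|<|\mu|$. If $d=0$, then $|\nu|=|\mu|$ and $\nu-\mu$ is a nonempty sum of positive coroots.

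Since bigraded pieces are finite dimensional, the claim shows that $\Delta_\mu(E)$ and $\nabla_\mu(E)$ have finite length and lie in $\sC^{\on{KM}}_{\le\mu}$. It also shows that no object of $\sC^{\on{KM}}_{\le\mu}$ has a nonzero piece above the top bidegree of $\Delta_\mu(\C)$. Let $r_\mu$ take the piece in that bidegree. Then $r_\mu$ is exact with kernel $\sC^{\on{KM}}_{<\mu}$, and its adjoints are $\Delta_\mu$ and $\nabla_\mu$.

(S) A Verma module is free over the enveloping algebra of the negative part, which is a domain. So its simple submodules are Verma modules, and it suffices to show that it cannot have two Verma composition factors. Let $f(q)$ be the Hilbert series of this enveloping algebra in the principal grading. The graded pieces of the Lie algebra have bounded dimension, so $f$ converges for $0<q<1$. Two Verma composition factors would give $f(q)\ge(q^a+q^b)f(q)$ for some $a,b\ge0$. This fails for $q$ near $1$.

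(J) We apply Section \ref{sss:kk} over $R$. The factors from imaginary roots are units, as the level is not critical. The factor from a positive real root $\gamma=\ca+m$ and an integer $j\geq1$ is, up to a nonzero constant,
\[
\langle\alpha,-\mu+\tau\rangle+\frac{m(1-v)}{kc_\alpha}-j .
\]
This is a unit unless $n=-m/kc_\alpha$ is an integer and $j=-\beta(\mu)$, where $\beta=\alpha+n$. In that case it equals $\ell_\beta$. Since $\kappa$ is negative, the integers $m$ and $n$ have the same sign, so $\gamma>0$ if and only if $\beta>0$. Thus the non-unit factors correspond exactly to the edges leaving $\mu$.

By \eqref{e:norm}, lowering the top bidegree of $\Delta_\mu(\C)$ by $j\gamma$ gives that of $\nabla_{s_\beta\mu}(\C)$. Hence $\sigma_\mu(\EE)$ is surjective, and its kernel has the bigraded character predicted by (J). It follows that the kernel has finite length and the predicted class.
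\end{proof}

\subsection{The Whittaker realization}\label{ss:whit}
The sign of $k$ plays no role in this subsection.

\subsubsection{}
The $\Io$-orbits on $X=\fL G/I$ are affine spaces indexed by $\wt W$. An orbit on $X$, or on $\fL G/P$, is \emph{relevant} if $\psi$ is trivial on its stabilizers. The twisted $(\Io,\psi)$-equivariant $D$-modules on an orbit form the category $\Vect$ if it is relevant, and vanish otherwise. The orbit of $w$ in $\fL G/P$ is relevant exactly when no $w^{-1}\alpha_i$, for $i\in\mathscr I$, is a root of $P$.

For $P=I$, this means that $w$ is maximal in $W_fw$. So for each $\mu\in\cL$ there is a unique relevant $w_\mu$ with $w_\mu^{-1}(0)=\mu$. We denote its orbit by $O_\mu$. We also put
\[
\cL_P=\{\mu\in\cL:\langle\alpha_j,\mu\rangle<0\text{ for all }j\in\mathscr J\}.
\]

\begin{lem}\label{l:orbits}
Let $w=w_\mu$, and let $s$ be a simple affine reflection.
\begin{enumerate}
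\item If $O_\nu$ lies in the boundary of $O_\mu$, then $\nu<\mu$ and $\Inv(\mu)\ne\emptyset$.
\item If $\alpha_s(\mu)\ne0$, then $ws=w_{s\mu}$, and $ws>w$ if and only if $\alpha_s(\mu)>0$.
\item One has $\alpha_s(\mu)=0$ if and only if $-w\alpha_s$ is a finite simple root.
\item The relevant orbits on $\fL G/P$ are those whose preimage in $X$ has open orbit $O_\mu$ for some $\mu\in\cL_P$.
\end{enumerate}
\end{lem}

\begin{proof}
We use throughout that $(w\beta)(0)=\beta(w^{-1}(0))$.

(1) The Bruhat order is generated by the relations $x>xs_\beta$ with $\beta>0>x\beta$. Here $\beta(x^{-1}(0))\le0$. So such a step either fixes $x^{-1}(0)$ or reflects it in an element of $\Inv(x^{-1}(0))$.

(3) The root $-w\alpha_s$ is finite if and only if $\alpha_s(\mu)=0$. As $-w^{-1}$ takes finite positive roots to positive roots, $-w\alpha_s$ is then positive and is not a sum of two finite positive roots.

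(2) By (3), no $w^{-1}\alpha_i$ equals $-\alpha_s$, so every $sw^{-1}\alpha_i$ is negative. The sign of $w\alpha_s$ is that of $\alpha_s(\mu)$.

(4) Represent an orbit by the $x$ with $x\alpha_j<0$ for all $j\in\mathscr J$, which indexes the open orbit in its preimage. If the orbit is relevant, then $x=w_\mu$ with all $\alpha_j(\mu)\le0$, and (3) excludes equality. Conversely, let $\mu\in\cL_P$. Then $w_\mu\alpha_j<0$ for $j\in\mathscr J$. The roots $w_\mu^{-1}\alpha_i$ are negative and vanish at $\mu$, whereas no root of the Levi of $P$ vanishes at $\mu$. So none of them is a root of $P$.
\end{proof}

\subsubsection{}
We deform the twisting using monodromic $D$-modules, as in \cite{BB93}. Let $\widehat G$ be the semidirect product of the simply connected affine Kac--Moody group of $\fg$, without loop rotation, with the length zero elements of $\wt W$. Let $\widehat T$ be its maximal torus. Then
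\[
\wt X=\widehat G/\Io\to X
\]
is a $\widehat T$-torsor, and we write $\wt O_\mu$ for the preimage of $O_\mu$. The coroot of $\beta=\alpha+n$ is $\cb=\ca+nc_\alpha K$ in $\widehat\ft=\ft\oplus\C K$.

A $D$-module on $\wt X$ has \emph{monodromy} $\xi_0\in\widehat\ft^*$ if $\widehat\ft$ acts locally finitely on its direct image sheaf on $X$, with generalized eigenvalues in $\xi_0$ plus the character lattice. For $h\in\widehat\ft$, the nilpotent part $\theta_h$ of this action is a $D$-module endomorphism. The modules on which every $\theta_h$ vanishes are the $\xi_0$-twisted $D$-modules on $X$.

Let $\xi=\xi_0+\eta$, where $\eta:\widehat\ft\to\fm$ is linear. Define $\sC_\xi$ to be the category of $(\Io,\psi)$-equivariant holonomic $D$-modules on $\wt X$ with monodromy $\xi_0$, equipped with an action of $R$ such that $\theta_h=\eta(h)$ for all $h$.

On a single $\wt O_\mu$, taking a fibre identifies such modules with finite length $R$-modules. The embedding $j$ of $\wt O_\mu$ is affine, so $j_!$ and $j_*$ are exact. By Lemma \ref{l:orbits}(1), $\sC_\xi$ therefore satisfies (H), with $\Delta_\mu=j_!$ and $\nabla_\mu=j_*$. When we work in Grothendieck groups we forget the action of $R$, and abbreviate $[\nabla_\mu(\C)]$ to $[\nabla_\mu]$. These classes form a basis.

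\subsubsection{}
The twisting $\kappa$ on $X$ is given by $\xi_0|_\ft=0$ and $\xi_0(K)=\pm\kappa/\kappa_b$, the sign being a matter of convention. Put $\eta|_\ft=\kappa_b(\tau,-)$ and $\eta(K)=v$. Then
\begin{equation}\label{e:xi}
\xi_0(\cb)\in\Z\iff nkc_\alpha\in\Z,\qquad\qquad \eta(\cb)=c_\alpha\ell_\beta .
\end{equation}
Write $\sC^{\on{Wh}}$ for the resulting category $\sC_\xi$.

\begin{pro}\label{p:whit}
The category $\sC^{\on{Wh}}$ realizes $\Gamma$.
\end{pro}

We will prove (J) and (S) by induction on $|\Inv(\mu)|$, letting $\xi$ vary over its orbit under the affine Weyl group. The inductive step uses the following functors.

\subsubsection{}
Let $s$ be a simple affine reflection. Let $Y$ be the quotient of $\widehat G$ by the subgroup generated by $\Io$ and the copy of $SL_2$ attached to $s$. Then $\wt X\to Y$ is the complement of the zero section in a rank two vector bundle with a symplectic form $\omega$, on which $\ca_s(\mathbb G_m)$ acts by scaling. Put
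\[
H=\{(a,b)\in\wt X\times_Y\wt X:\omega(a,b)=1\}.
\]
Its projections $p,q$ to $\wt X$ are $\mathbb A^1$-bundles. We set
\[
\Phi^!=q_!p^\dagger,\qquad \Phi^*=q_*p^\dagger .
\]
The correspondence $H$ is stable under $\Io$, and under $\widehat T$ acting by $(t,s(t))$. So these functors preserve $(\Io,\psi)$-equivariance and change $\xi$ to $s\xi$.

\begin{lem}\label{l:int}
\begin{enumerate}
\item If $\alpha_s(\mu)>0$, then $\Phi^!\Delta_\mu=\Delta_{s\mu}$ and $\Phi^*\nabla_\mu=\nabla_{s\mu}$. The map $\sigma_{s\mu}$ is the composite $\Phi^!\Delta_\mu\to\Phi^!\nabla_\mu\to\Phi^*\nabla_\mu$.
\item Let $M$ be an ind-holonomic $D$-module with monodromy $\xi_0$, and let $\theta=\theta_{\ca_s}$. If $\xi_0(\ca_s)\notin\Z$, then $\Phi^!M\to\Phi^*M$ is an isomorphism. Otherwise, its cone has cohomology $\ker\theta$ in degree $-1$ and $\on{coker}\theta$ in degree $0$, and no other.
\item The functors $\Phi^!$ and $\Phi^*$ induce the same map on Grothendieck groups. It sends $[\nabla_\mu]$ to $[\nabla_{s\mu}]$ for every $\mu$.
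\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{l:orbits}(2), $q$ maps $p^{-1}(\wt O_\mu)$ isomorphically onto $\wt O_{s\mu}$.

(2) Let $\overline H$ be the quotient of $\wt X\times_Y\wt X$ by scaling of the first factor. It is a $\mathbb P^1$-bundle over $\wt X$ which compactifies $q$, and the complement of $j:H\to\overline H$ is a section. So it suffices to compute the kernel and cokernel of $j_!p^\dagger M\to j_*p^\dagger M$. We may do this after pulling back to $\wt X\times_Y\wt X$. There the map is pulled back, along the smooth morphism
\[
(a,b)\mapsto(a,\omega(a,b))\in\wt X\times\mathbb A^1,
\]
from the map between the two extensions of $\on{act}^\dagger M$ across $\wt X\times0$. Here $\on{act}(a,z)=a/z$ for $z\in\mathbb G_m$.

Since $M$ is monodromic, $\on{act}^\dagger M=M[z,z^{-1}]z^{-\xi_0(\ca_s)-\theta}$. Its unipotent nearby cycles at $z=0$ vanish if $\xi_0(\ca_s)\notin\Z$. Otherwise they equal $M$, with logarithm of monodromy proportional to $\theta$. The kernel and cokernel of $j_!\to j_*$ are those of this logarithm \cite{Bei}, which proves (2).

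(3) For $M$ of finite length, $\ker\theta$ and $\on{coker}\theta$ have the same class, so the first claim follows from (2). For the second, we may assume by (1) that $\alpha_s(\mu)\le0$. Then $w=w_\mu$ satisfies $ws<w$. The class of $\Phi^*\nabla_\mu(\C)$ is determined by the Euler characteristics of its $!$-fibres, and these vanish except over the orbits of $w$ and $ws$.

Choose coordinates $(a_1,a_2)$ on the plane through $w$ so that it meets $\wt O_\mu$ in $\{a_2\ne0\}$. The root subgroup of $-w\alpha_s$ acts on this plane by shears. So $\nabla_\mu(\C)$ is given on $\{a_2\neq 0\}$ by the connection
\[
e^{c\,a_1/a_2}\,a_2^{\xi_0(\ca_s)}
\]
for a constant $c$. By Lemma \ref{l:orbits}(3), $c\ne0$ exactly when $\alpha_s(\mu)=0$.

The fibre over $ws$ is the de Rham cohomology of this connection on the line $a_2=1$. The fibre over $w$ is its cohomology on the punctured line $a_1=1$, $a_2\neq0$. In both cases $H^i$ contributes in degree $d-1+i$, where $d=\dim\wt O_\mu$. If $c=0$, the first is a line in $H^0$ and the second has Euler characteristic zero. If $c\ne0$, the first vanishes and the second is a line in $H^1$. In either case we obtain the Euler characteristics of $\nabla_{s\mu}(\C)$.
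\end{proof}

\begin{proof}[Proof of Proposition \ref{p:whit}]
If $\Inv(\mu)=\emptyset$, then $\sigma_\mu$ is an isomorphism by Lemma \ref{l:orbits}(1), and both (J) and (S) are clear. Otherwise choose $s$ with $\alpha_s(\mu)<0$, and put $\nu=s\mu$. Then
\begin{equation}\label{e:inv}
\Inv(\mu)=\{\alpha_s\}\sqcup s\Inv(\nu).
\end{equation}
We apply the inductive hypothesis to $\nu$ and $s\xi$.

\emph{The sum formula.} Fix an arc $\phi$. We claim that the cone of $\sigma_\mu(\EE)$ has cohomology of finite length, and class
\begin{equation}\label{e:sum}
-\sum_{\beta\in\Inv(\mu),\ \xi_0(\cb)\in\Z}\ord\phi(\eta(\cb))\cdot[\nabla_{s_\beta\mu}].
\end{equation}
By Lemma \ref{l:int}(1), this cone is an extension of two complexes. One is $\Phi^!$ of the cone of $\sigma_\nu(\EE)$. By induction and Lemma \ref{l:int}(3), it contributes the terms of \eqref{e:sum} with $\beta\in s\Inv(\nu)$. The other is the cone of $\Phi^!\nabla_\nu(\EE)\to\Phi^*\nabla_\nu(\EE)$. Here $\theta$ is multiplication by $-\phi(\eta(\ca_s))$, which is surjective on $\EE$ with kernel of length $\ord\phi(\eta(\ca_s))$. By Lemma \ref{l:int}(2), this cone contributes the term $\beta=\alpha_s$ if $\xi_0(\ca_s)\in\Z$, and vanishes otherwise. The claim follows from \eqref{e:inv}.

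The cokernel of $\sigma_\mu(\EE)$ has finite length and is $\epsilon$-divisible, so it is zero. In view of \eqref{e:xi}, this proves (J). Applying the snake lemma to multiplication by $\epsilon$, we also see that $\Delta_\mu(\C)$ has class $[\nabla_\mu]$.

\emph{The socle, nonintegral case.} From now on we write $\Delta_\mu$ for $\Delta_\mu(\C)$. Suppose $\xi_0(\ca_s)\notin\Z$. Then $\Phi=\Phi^!=\Phi^*$ is $t$-exact, because $q$ is affine. Its square is the identity on Grothendieck groups, so it induces a bijection on simple objects. A simple object is standard exactly when its class is some $[\nabla_\lambda]$, and $\Phi$ permutes these classes.

The right adjoint $p_*q^\dagger$ of $\Phi$ differs from $\Phi$ by translation by $\ca_s(-1)$, which fixes monodromic modules up to isomorphism. Hence $\Hom(L,\Delta_\mu)\simeq\Hom(\Phi L,\Delta_\nu)$ for every simple $L$. So (S) passes from $\Delta_\nu$ to $\Delta_\mu=\Phi\Delta_\nu$.

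\emph{The socle, integral case.} Suppose $\xi_0(\ca_s)\in\Z$. Then $\xi_0$ and $s\xi_0$ define the same monodromy, and after shifting by a character we may assume $\xi_0(\ca_s)=0$. The twisting now descends along the $\mathbb P^1$-bundle $\pi:X\to X_s$ of type $s$.

Let $\lambda$ be any vertex. Since $\pi$ is proper and $O_\lambda\to X_s$ is affine, $\pi_*\Delta_\lambda$ lies in degrees $\ge0$. Thus for any holonomic twisted $D$-module $M$ on $X_s$,
\[
\Hom(\pi^\dagger M,\Delta_\lambda)=\Hom(M,\pi_*\Delta_\lambda[-1])=0 .
\]
So a simple object pulled back from $X_s$ embeds in no standard object, and in particular is not standard.

The union $O_\mu\sqcup O_\nu$ is a $\mathbb P^1$-bundle over its image in $X_s$, with section $O_\nu$. This gives an exact sequence
\[
0\to\Delta_\nu\to\Delta_\mu\to\pi^\dagger\pi_*\Delta_\nu\to0 .
\]
All composition factors of the last term are pulled back from $X_s$. Therefore $\Delta_\mu$ has the same socle and the same standard composition factors as $\Delta_\nu$.
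\end{proof}

\subsection{The tamely ramified fundamental local equivalence}
It remains to return to DG categories. We do so for all $P$ at once.

\begin{lem}\label{l:derived}
The functor $\on{Av}_!:D_\kappa(\fL G/P)^{\Io,\psi}\to\Whit_\kappa(P)$ is an equivalence. Both its source and $\cgk\md^{\check P}$ have the form $\on{Ind}D^b(\sA)$, where $\sA$ consists of the finite length objects in the heart.
\end{lem}

\begin{proof}
The source is compactly generated by the $!$-extensions $\Delta_\mu$ from the relevant orbits. Together with the $*$-extensions, these satisfy the hypotheses of Lemma \ref{l:dg}, by base change and Lemma \ref{l:orbits}.

By Section \ref{sss:baby}, $\on{Av}_!$ is fully faithful, so we need only show that its image generates. The $\fL N$-orbit of $w$ supports Whittaker sheaves under the same condition as its $\Io$-orbit, namely that no $w^{-1}\alpha_i$ be a root of $P$. For such $w$, the roots $w^{-1}(-\alpha+n)$ with $\alpha>0$ and $n\ge1$ are positive, so $\fL^+N$ acts transitively on the $\Io$-orbit. Hence for $M\in\Whit_\kappa(P)$, the complex $\on{RHom}(\on{Av}_!\Delta_\mu,M)$ is a shift of the $!$-fibre of $M$ at $w_\mu$. If all of these vanish, then $M$ vanishes on every $\fL N$-orbit, and so $M=0$.

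For $\cgk\md^{\check P}$, apply Lemma \ref{l:dg} to the parabolic Verma modules and their contragredient duals. The former are compact generators by Section \ref{sss:km}. They are quotients of Verma modules, so they have finite length and satisfy the condition on the order. The latter are coinduced from the Levi as $\check P$-modules, so Frobenius reciprocity gives the required $\on{RHom}$.
\end{proof}

\begin{theo}\label{t:tame}
There is an equivalence $\Whit_\kappa^{\on{aff}}\simeq\cgk\md^{\check I}$. It sends the standard, simple and costandard objects of $O_\mu$ to those of highest weight $-\mu-\crho$.
\end{theo}

\begin{proof}
By Propositions \ref{p:km} and \ref{p:whit} and Theorem \ref{t:rigid}, there is an $R$-linear equivalence $\sC^{\on{Wh}}\simeq\sC^{\on{KM}}$ preserving labels. It restricts to
\begin{equation}\label{e:heart}
\sC^{\on{Wh},\circ}\simeq\sC^{\on{KM},\circ}.
\end{equation}
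This matches standard and costandard objects, since they are the projective covers and injective hulls of the $L_\mu$ in $\sC^\circ_{\le\mu}$. Now apply $\on{Ind}D^b$ and Lemma \ref{l:derived}.
\end{proof}

\subsection{Parahoric fundamental local equivalences}

\begin{theo}\label{t:par}
For every $I\subset P\subset\fL^+G$, there is an equivalence $\Whit_\kappa(P)\simeq\cgk\md^{\check P}$, matching standard, simple and costandard objects by the same rule.
\end{theo}

\begin{proof}
The fibres of $X\to\fL G/P$ are flag varieties, so they are connected and have no first cohomology. Pullback therefore identifies the finite length objects in the heart of $D_\kappa(\fL G/P)^{\Io,\psi}$ with a Serre subcategory of $\sC^{\on{Wh},\circ}$. By Lemma \ref{l:orbits}(4), its simple objects are the $L_\mu$ with $\mu\in\cL_P$.

On the dual side, the $\check P$-integrable modules form a Serre subcategory of $\sC^{\on{KM},\circ}$. It contains $L_\mu$ if and only if $\langle\alpha_j,-\mu-\crho\rangle\ge0$ for all $j\in\mathscr J$, that is, if and only if $\mu\in\cL_P$. So \eqref{e:heart} matches the two subcategories, and we conclude as in Theorem \ref{t:tame}.
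\end{proof}

\appendix

\section{Proof in the general case}\label{a:general}

Let $P$ be $I$ or $\fL^+G$. For any reductive $G$, both categories are direct sums indexed by $\cL/\check Q$. For $\Whit_\kappa(P)$ this group indexes the components of $\fL G/P$, and for $\cgk\md^{\check P}$ it indexes the characters of the center of $\cG$. We will produce an equivalence that preserves these gradings.

\subsection{Negative level}\label{ss:neg}
Let $G$ be simple and adjoint, and $\kappa$ negative. The orbit $O_\mu$ lies in the component $[\mu]$. Since $2\crho\in\check Q$, undoing the translation of Section \ref{sss:baby} moves it to $[\mu+\crho]$. So the equivalence of Theorem \ref{t:par} inverts the grading. The pinned automorphism of $\cG$ given by $-w_\circ$, for $w_\circ$ the longest element of $W_f$, preserves $\check P$ and $\ck$ and also inverts the grading. The composite of the two is a graded equivalence.

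\subsection{Positive level}
Let $G$ be simple and adjoint, and $\kappa$ positive. The graph $\Gamma$ is unchanged under $k\mapsto-k$. Section \ref{ss:whit} and the Whittaker halves of Lemma \ref{l:derived} and Theorem \ref{t:par} did not use the sign of $k$. Hence $\Whit_\kappa(P)\simeq\on{Ind}D^b(\sA)$, where $\sA$ consists of the finite length $\check P$-integrable modules at the negative level $2\ck_c-\ck$. Contragredient duality and Section \ref{sss:km} give
\[
\on{Ind}D^b(\sA)\simeq\on{Ind}D^b(\sA^{\on{op}})\simeq(\on{Ind}D^b(\sA))^\vee\simeq\cgk\md^{\check P}.
\]
Each step preserves or inverts the grading. If necessary, we correct the result as in Section \ref{ss:neg}.

\subsection{Tori}
For $G=T$, the reduced affine Grassmannian is the discrete set $\cL$. The dual category is compactly generated by the Fock modules, which are also indexed by $\cL$. As $\ck$ is nondegenerate, each Fock module is coinduced from $\check T$ as an $\fL^+\check T$-module. So they are mutually orthogonal, with derived endomorphisms $\C$. Both categories are therefore $\bigoplus_{\cL}\Vect$.

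\subsection{Products and finite isogenies}
For general $G$, put $G'=G^{\on{ad}}\times G/[G,G]$. This is a product of simple adjoint groups and a torus, and $\kappa$ is a sum of nondegenerate levels on the factors. Both categories for $G'$ are the tensor products of those for the factors, so we have a graded equivalence for $G'$.

The isogeny $G\to G'$ identifies the reduced flag variety of $G$ with the union of the components for $G'$ indexed by the subgroup $\cL/\check Q$. Dually, $\check P$ is the quotient of $\check P'$ by a finite central subgroup. The category $\cgk\md^{\check P}$ is the summand of $\cgk\md^{\check P'}$ on which this subgroup acts trivially, and so it is also the sum of the pieces indexed by $\cL/\check Q$. The graded equivalence for $G'$ thus restricts to one for $G$. This completes the proof of the main theorem. \qed

\end{document}
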